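# Exact Bipartite Matching in Nearly-Linear Space with $\widetilde O(\sqrt n)$ Deterministic Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Several basic graph problems are linear programs
$$\min_{y\in\mathbb R^d}\ \langle c,y\rangle\quad\text{subject to}\quad\langle a_i,y\rangle\ge b_i\quad(i=1,\dots,m),$$
with one variable per vertex and one sparse constraint per edge. We study such programs when the constraints arrive in a stream. We give a deterministic algorithm that solves them to high accuracy in $\widetilde O(\sqrt d)$ passes, using memory for only $\widetilde O(d)$ constraints and numbers.

As a corollary, an exact maximum-weight matching of an $n$-vertex bipartite graph can be found deterministically in $\widetilde O(\sqrt n)$ passes and $\widetilde O(n)$ bits. The best previous bound in this space was $n^{3/4+o(1)}$ passes, which needed randomness and unit weights. We obtain the same bounds for directed shortest paths with negative lengths.

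Our method builds on the inner and outer approximations with which Dong, Jiang, Lee, Padmanabhan and Ye combine cutting-plane and interior-point methods. The main new step shows that $\widetilde O(\sqrt d)$ cuts, chosen together, repair the damage done by one interior-point step.

## 1 Introduction

A semi-streaming algorithm reads the edges of an $n$-vertex graph in a sequence of passes and has $\widetilde O(n)$ bits of memory [FKM+05]. This is enough to hold a matching or a shortest-path tree, but not the graph. How many passes are needed to find a maximum matching is a long-standing question in this model.

The dual of bipartite matching is a linear program with $n$ variables and one 2-sparse constraint per edge. We therefore consider the following problem.

**Problem 1.1.** Let $\mathcal K=\{y\in\mathbb R^d:\langle a_i,y\rangle\ge b_i\text{ for all }i\in[m]\}$. The entries of $a_i$, $b_i$ and the objective $c$ are integers of absolute value at most $U$. Each $a_i$ has between $1$ and $k$ nonzero entries. The first $2d$ constraints describe the box $[-1,1]^d$, and the others arrive in a stream in arbitrary order. Assume that
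$$-b_i\ge\|a_i\|/2\qquad\text{for all }i.\tag{1.1}$$
Given $\epsilon\in(0,1)$, find a point $y\in\mathcal K$ and a set $S$ of constraints, including the box, such that
$$\langle c,y\rangle\le\mathrm{OPT}(S)+\epsilon.$$
Here $\mathrm{OPT}(S)$ is the optimal value under the constraints in $S$ alone.

Assumption (1.1) only supplies a starting point, and Section 5.1 removes it. Throughout, $\widetilde O$ hides factors polynomial in $\log(mU/\epsilon)$.

**Prior works.** Table 1 lists bounds for exact bipartite matching. On dense graphs, the best one in nearly-linear space is $n^{3/4+o(1)}$ passes. Reaching $\widetilde O(\sqrt n)$ passes has required $\widetilde O(n^{1.5})$ space. The special case of directed reachability has a randomized semi-streaming algorithm with $n^{1/2+o(1)}$ passes [JLS19, AJJ+22].

| Reference | Method | Passes | Space | Deterministic? |
|---|---|---|---|---|
| Folklore, from [HK73] | Augmenting paths (unweighted) | $\widetilde O(n)$ | $\widetilde O(n)$ | ✓ |
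| [LSZ+23] | Interior point | $\widetilde O(\sqrt m)$ | $\widetilde O(n)$ | |
| [AJJ+22] | First-order method and reachability (unweighted) | $n^{3/4+o(1)}$ | $\widetilde O(n)$ | |
| [BSW26] | Robust interior point | $\widetilde O(\sqrt n)$ | $\widetilde O(n^{1.5})$ | |
| **This paper** | Cutting planes and interior point | $\widetilde O(\sqrt n)$ | $\widetilde O(n)$ | ✓ |

*Table 1: Streaming algorithms for exact bipartite matching with $n$ vertices and $m$ edges.*

Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai [BBE+22] showed that a cutting-plane method needs to collect only $\widetilde O(n)$ edges. It collects them one at a time, and they asked whether taking more constraints per iteration can reduce the number of iterations. Together, these results raise the following question:

> *Can exact bipartite matching be solved with the $\widetilde O(n)$ edges of a cutting-plane method and the $\widetilde O(\sqrt n)$ passes of an interior-point method at the same time?*

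We show that it can, and that no randomness is needed.

### 1.1 Our results

**Theorem 1.2 (Main result).** A deterministic algorithm solves Problem 1.1 in $\widetilde O(\sqrt d)$ passes and $\widetilde O(dk)$ bits of memory, with $|S|=\widetilde O(d)$.

The next two consequences are proved in Appendix A. In both, $\widetilde O$ hides factors polynomial in $\log(nC)$.

**Theorem 1.3 (Matching).** In an $n$-vertex bipartite graph with edge weights in $\{1,\dots,C\}$, a maximum-weight matching can be found deterministically in $\widetilde O(\sqrt n)$ passes and $\widetilde O(n)$ bits.

**Theorem 1.4 (Shortest paths).** In an $n$-vertex directed graph with integer lengths in $[-C,C]$ and no negative cycle, a shortest-path tree from a given source can be found deterministically in $\widetilde O(\sqrt n)$ passes and $\widetilde O(n)$ bits.

We know of no earlier deterministic semi-streaming algorithm with $n^{1-\Omega(1)}$ passes for either problem on dense graphs.

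#### 1.1.1 Limitations

We bound passes and all working memory, but not running time: two subroutines use exhaustive search within the allowed space. The logarithmic factors are large and have not been optimized. Our theorems do not cover non-bipartite matching, or flows with edge capacities, which [BSW26] handles in larger space. We also do not show that $\sqrt n$ passes are necessary. The lower bound of [GO16] is $\Omega(\log n/\log\log n)$.

### 1.2 Technical challenges in prior works

**Cutting-plane methods.** These keep few constraints, but each query point depends on the previous cut. A pass may reveal only one violated constraint, so the usual analysis gives $\widetilde O(d)$ passes.

**Interior-point methods.** The logarithmic barrier needs to remember only the current point, but takes $\widetilde O(\sqrt m)$ steps. The weighted path of Lee and Sidford [LS14] takes $\widetilde O(\sqrt d)$ steps, but assigns each of the $m$ constraints a weight that depends on the history of the run. Keeping a $d$-dimensional record of every step uses $d^{1.5}$ space.

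**Sparsification.** One could replace the weights by a fresh spectral sparsifier after each step. In nearly-linear space, this causes relative errors of $1/\mathrm{polylog}(d)$. A step gains only about $1/\sqrt d$, so it cannot pay for such errors.

### 1.3 Our algorithmic framework

**Main idea: an inner and an outer set.** Dong, Jiang, Lee, Padmanabhan and Ye [DJL+22] place an unknown feasible set between explicit sets $\mathcal K_{\rm in}\subseteq\mathcal K\subseteq\mathcal K_{\rm out}$. They take interior-point steps using these explicit sets, and pay for new information only where a test shows the approximation to be inadequate. Their cost is oracle calls. We apply the same principle with memory as the cost.

Our outer set is cut out by the stored constraints, each of which has a positive multiplier. The multipliers certify a lower bound on the optimum. They also define an ellipsoid around the current point, which is our inner set. One pass measures how close each constraint in the stream comes to this ellipsoid. If none is close, we take an interior-point step and store nothing. Otherwise we also add weight to the close constraints.

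**First ingredient: cutting many times at once.** The volume potential of [DJL+22] credits one cut at a time. We replace it by a soft maximum of closeness over all constraints. If each constraint receives weight proportional to its term in this potential, then the potential drops by more than the interior-point step can raise it. The total added weight is at most $\sqrt d$.

**Second ingredient: storing few of the cuts.** The added weight is spread over all $m$ constraints. We thin it to $\widetilde O(\sqrt d)$ constraints and adjust the old multipliers so that the certificate stays exact. The resulting error can be large in Frobenius norm. We show that it is small in the norm that the potential actually sees. Over $\widetilde O(\sqrt d)$ iterations, we store $\widetilde O(d)$ constraints.

Several other ideas are borrowed. Controlling the ratio of leverage score to weight with a soft maximum comes from [LS14]. Random sparsification of interior-point steps appears in [CLS19, BLSS20]. Our thinning routine is a form of the discrepancy-based merge-and-reduce method of [CM96].

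## 2 Notation and preliminaries

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and inner product. **For matrices, these always mean the Frobenius norm and inner product.** Note that $0\preceq A\preceq A'$ implies $\|A\|\le\|A'\|$.

Let $L=\lceil\log_2(mU/\epsilon)\rceil$. By decreasing $\epsilon$, we may assume that $L$ exceeds a sufficiently large absolute constant.

### 2.1 Facts from linear algebra

**Fact 2.1 ([Csa76, BCP83]).** Any bit of the inverse or the characteristic polynomial of a rational matrix can be computed in space polylogarithmic in the input length. In particular, positive semidefiniteness can be tested in that space.

**Theorem 2.2 ([BSS12]).** Let $A=\sum_iz_iz_i^\top$ with $z_i\in\mathbb R^d$, and let $\theta\in(0,1)$. There are $\mu_i\ge0$, of which $O(d/\theta^2)$ are nonzero, such that $A\preceq\sum_i\mu_iz_iz_i^\top\preceq(1+\theta)A$.

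**Corollary 2.3.** Suppose each row $a_i$ arrives with a positive coefficient $\sigma_i$ of $\widetilde O(1)$ bits, and let $A=\sum_i\sigma_ia_ia_i^\top$. In one pass and $\widetilde O(dk)$ bits, we can deterministically reweight $\widetilde O(d)$ rows to obtain $\widetilde A$ with $A\preceq\widetilde A\preceq1.005A$.

*Proof.* Set $\theta=1/(500L)$. Merge blocks of $O(d/\theta^2)$ rows along a binary tree, applying Theorem 2.2 at each merge. At most $L+1$ blocks are held at a time. Rounding the $\mu_i$ up to multiples of $\theta$ changes the factor to $1+2\theta$. Suitable multipliers can therefore be found by exhaustive search and checked by Fact 2.1. The total factor is at most $(1+2\theta)^{L+1}\le1.005$. ∎

The next lemma bounds the change in a Hessian when multipliers are adjusted.

**Lemma 2.4.** Suppose $\|u_i\|\le1$, $w_i\ge0$, $\sum_iw_iu_iu_i^\top=I$ and $|\kappa_i|\le1.01$. Define
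$$T[z]=\sum_i\kappa_iw_i\langle u_i,z\rangle\,u_iu_i^\top .$$

1. For all $z$, we have $\|T[z]\|\le1.01\|z\|$.
2. If $A\succeq0$, $\pi_i\ge0$ and $A'=\sum_i\pi_iu_iu_i^\top$, then $\sum_i\pi_i\|A^{1/2}T[u_i]\|^2\le2\|A\|\|A'\|$.

*Proof.* Put $\zeta_i=\kappa_i\langle u_i,z\rangle$. Using $2\zeta_i\zeta_j\le\zeta_i^2+\zeta_j^2$,
$$\|T[z]\|^2=\sum_{i,j}w_iw_j\zeta_i\zeta_j\langle u_i,u_j\rangle^2\le\sum_iw_i\zeta_i^2\|u_i\|^2\le1.01^2\|z\|^2 .$$

For the second part, take orthonormal eigendecompositions $A=\sum_a\lambda_ae_ae_a^\top$ and $A'=\sum_b\mu_bf_bf_b^\top$. The map $z\mapsto\|A^{1/2}T[z]\|^2$ is a quadratic form, so the sum in question equals $\sum_{a,b}\lambda_a\mu_bM_{ab}$, where
$$M_{ab}=\|T[f_b]e_a\|^2=\|T[e_a]f_b\|^2 .$$
By the first part, every row and column of $M$ sums to at most $1.01^2\le2$. The Cauchy–Schwarz inequality gives $\sum_{a,b}\lambda_a\mu_bM_{ab}\le2\|\lambda\|\|\mu\|$. ∎

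### 2.2 Deterministic thinning

**Theorem 2.5 ([Pin94]).** For vectors $z_l$ in a Euclidean space and independent uniform signs $\varepsilon_l$,
$$\Pr\Big[\big\|\textstyle\sum_l\varepsilon_lz_l\big\|>\theta\big(\sum_l\|z_l\|^2\big)^{1/2}\Big]\le2e^{-\theta^2/2}.$$

**Lemma 2.6 (Thinning).** Suppose items arrive with weights $\pi_i\ge0$ that are multiples of $2^{-B}$ and sum to at most $P$, where $P\ge1$. Let $\mathcal F$ be a family of $F$ maps from items to Euclidean spaces, each satisfying
$$\|\varphi(i)\|\le1\text{ for all }i,\qquad\sum_i\pi_i\|\varphi(i)\|^2\le1 .$$
Let $\gamma\in(0,1]$ and $J=B+\lceil\log_2P\rceil+1$. A deterministic one-pass algorithm holding $O(PJ^3\gamma^{-2}\log(2F))$ items finds weights $\hat\pi\ge0$, supported on the items held, such that
$$\sum_i\hat\pi_i=\sum_i\pi_i,\qquad\Big\|\sum_i(\hat\pi_i-\pi_i)\varphi(i)\Big\|\le\gamma\quad\text{for all }\varphi\in\mathcal F .$$

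*Proof.* Let $\lambda=2\sqrt{\ln(8F)}$ and $n_0=\lceil\lambda^2J^2P/\gamma^2\rceil$. For $j=0,\dots,J-1$, keep a buffer of copies of items, each copy having weight $\omega_j=2^{j-B}$. Insert copies of each arriving item according to the binary expansion of its weight.

When a buffer reaches $2n_0$ copies, pair them up. From each pair, move one copy to the next buffer and discard the other. Make these choices so that, for every $\varphi\in\mathcal F$ and both $\psi=\varphi$ and $\psi=\|\varphi\|^2$,
$$\Big\|\sum_{\rm moved}\psi-\sum_{\rm discarded}\psi\Big\|\le\lambda\Big(\sum_{\rm buffer}\|\varphi\|^2\Big)^{1/2}.\tag{2.1}$$
Such a choice exists. Since $\|\psi\|\le\|\varphi\|$, the squared differences within pairs sum to at most $2\sum_{\rm buffer}\|\varphi\|^2$. By Theorem 2.5, a random choice violates each of the $2F$ conditions with probability at most $2e^{-\lambda^2/4}=1/(4F)$. We find a good choice by exhaustive search.

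Each halving preserves total weight, so the last buffer never fills. The final contents of the buffers define $\hat\pi$.

Fix $\varphi$, and let $V_j$ be the sum of $\omega_j\|\varphi\|^2$ over all copies that ever enter buffer $j$. That buffer is halved at most $P/(2n_0\omega_j)$ times. By (2.1) and Cauchy–Schwarz, these halvings change the weighted sum of either $\psi$ by a total of at most
$$\lambda\sqrt{PV_j/(2n_0)},$$
which is at most $\gamma/J$ if $V_j\le2$.

The copies entering buffer $j$ belong to the weighting obtained from $\pi$ by performing all halvings at levels below $j$. Induction, using $\psi=\|\varphi\|^2$, therefore gives $V_j\le1+j\gamma/J\le2$. Summing the errors for $\psi=\varphi$ over the $J$ levels completes the proof. ∎

## 3 Our algorithm

We describe and analyze the algorithm in exact arithmetic. Section 5.2 accounts for rounding, including the rounding of weights required by Lemma 2.6. The parameters are
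$$p=L^2,\quad\alpha=L^{-3},\quad\gamma=L^{-6},\quad\overline W=dL^{12},\quad\beta=\frac{1}{L^{10}\sqrt d},\quad\tau=\lceil10L/\beta\rceil .$$

### 3.1 The inner and outer sets

The state is a triple $(y,x,t)$ with $y\in\mathbb R^d$, $x\in\mathbb R^m_{\ge0}$ and $t>0$. The support $S$ of $x$ is the set of stored constraints, and it contains the box. We maintain
$$s_i:=\langle a_i,y\rangle-b_i>0\ \text{ for all }i\in[m],\qquad\sum_ix_ia_i=tc .\tag{3.1}$$

**The outer set.** Let $\mathcal K_{\rm out}$ be the polytope defined by $S$. Put $w_i=x_is_i$ and $W=\sum_iw_i$. For every $z\in\mathcal K_{\rm out}$,
$$t\langle c,y-z\rangle=\sum_ix_i\big(s_i-(\langle a_i,z\rangle-b_i)\big)\le W .\tag{3.2}$$
Our goal is thus to increase $t$ while keeping $W$ bounded.

**The inner set.** Define
$$H=\sum_{i\in S}\frac{x_i}{s_i}a_ia_i^\top,\qquad u_i=\frac{H^{-1/2}a_i}{s_i},\qquad\ell_i=\|u_i\|^2 .$$
The box constraints make $H$ positive definite. The quantities $u_i$ and $\ell_i$ are defined for every constraint, stored or not. The ellipsoid
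$$\mathcal K_{\rm in}=\{y+z:z^\top Hz\le1\}$$
lies in $\mathcal K$ exactly when all $\ell_i\le1$. We enforce this through the potential
$$\Phi=\sum_{i=1}^m\ell_i^{\,p}.$$

Call a state **valid** if (3.1) holds, $\Phi\le1$ and $W\le\overline W$. With $g=\sum_iw_iu_i$, we have
$$\sum_iw_iu_iu_i^\top=I,\qquad H^{1/2}g=tc,\qquad\|g\|\le\sqrt W .\tag{3.3}$$
The last bound follows from $\|g\|^2=\sum_iw_i\langle u_i,g\rangle\le\sqrt W\|g\|$.

### 3.2 Details of our algorithm

The response of $\Phi$ to changes in $H$ and in the slacks is governed by
$$G=\sum_{i=1}^m\ell_i^{\,p-1}u_iu_i^\top,\qquad h=\sum_{i=1}^m\ell_i^{\,p}u_i .$$
The matrix $G$ is too large to store, so we compute only the information about it listed in Step 1.

> **Algorithm 1.** Start from the state of Lemma 5.1. Repeat Steps 1–4 for $\tau$ iterations, then return $y$ and $S$.
>
> 1. **Test the inner set (first pass).** Compute $\Phi$, $h$, and $u_j^\top Gu_j$ for each $j\in S$. Using Corollary 2.3, also compute $\widetilde G$ with $G\preceq\widetilde G\preceq1.01G$. Let $N=\|\widetilde G\|+\|h\|$.
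> 2. **Choose the step.** Set $\eta=\alpha/N$ if $\Phi\ge1/2$, and $\eta=0$ otherwise. Define
> $$\pi_i=\eta\,\ell_i^{\,p},\qquad v=\eta h-\beta g .$$
> 3. **Choose the cuts (second pass).** If $\eta=0$, set $\hat\pi=0$. Otherwise, thin $\pi$ to $\hat\pi$ by Lemma 2.6, with $P=\sqrt d$ and the family $\mathcal F$ below. Let $r=\sum_i\hat\pi_iu_i-\eta h$.
> 4. **Update.** Set
> $$y'=y+H^{-1/2}v,\qquad x_i'=x_i\big(1-\langle u_i,v+r\rangle\big)+\frac{\hat\pi_i}{s_i},\qquad t'=(1+\beta)t .$$

In the step $v$, the term $-\beta g$ is the usual interior-point direction. The term $\eta h$ moves away from the constraints close to $\mathcal K_{\rm in}$. The vector $r=\sum_i(\hat\pi_i-\pi_i)u_i$ is the thinning error, which the old multipliers absorb.

**The family $\mathcal F$.** Let $\delta_i=\langle u_i,v\rangle$ and $\kappa_i=1/(1+\delta_i)$, and define $T$ as in Lemma 2.4. Put
$$q=\sum_{j\in S}\kappa_jw_j\,(u_j^\top Gu_j)\,u_j,\qquad\Theta_i=\kappa_iu_iu_i^\top-T[u_i].$$
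Then $\langle q,z\rangle=\langle G,T[z]\rangle$ for all $z$. The family consists of these $|S|+4$ maps:

- (a) $i\mapsto\langle z,u_i\rangle$, for each $z\in\{u_j:j\in S\}\cup\{q/(2N),\ g/\sqrt{\overline W}\}$;
- (b) $i\mapsto u_i^\top\widetilde Gu_i/N$;
- (c) $i\mapsto\widetilde G^{1/2}\Theta_i/(3\sqrt N)$.

Each map is determined by the state, the results of the first pass, and the arriving constraint.

## 4 Our analysis

Fix an iteration that starts from a valid state. Primes denote values after the update. Let
$$G_+=\sum_i\ell_i^{\,p}u_iu_i^\top,\qquad\text{so that}\qquad\sum_i\pi_iu_iu_i^\top=\eta G_+ .$$
Validity gives $\ell_i\le1$, and hence $G_+\preceq G\preceq\widetilde G$. All three matrices have norm at most $N$. By (3.3),
$$\beta\|g\|\le L^{-4},\qquad|\delta_i|\le\|v\|\le\alpha+L^{-4}\le2\alpha .\tag{4.1}$$
In particular, $1/1.01\le\kappa_i\le1.01$, so Lemma 2.4 applies.

### 4.1 The error from thinning

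**Lemma 4.1.** Suppose $\Phi\ge1/2$, and let $E=\sum_i(\hat\pi_i-\pi_i)\Theta_i$. Then $\hat\pi$ has $\widetilde O(\sqrt d)$ nonzero entries and total weight at most $\sqrt d$. Moreover:

1. $|\langle u_j,r\rangle|\le\gamma$ for all $j\in S$, and $|\langle g,r\rangle|\le\sqrt d$;
2. $|\langle G,T[r]\rangle|\le2\gamma N$;
3. $\sum_i\hat\pi_i\,u_i^\top\widetilde Gu_i\ge\eta\langle G,G_+\rangle-\gamma N$;
4. $\langle G,E^2\rangle\le9\gamma^2N$.

*Proof.* We check the hypotheses of Lemma 2.6. Since $\operatorname{tr}G=\Phi$, we have $N\ge\|G\|\ge\Phi/\sqrt d$. Therefore $\sum_i\pi_i=\alpha\Phi/N\le\sqrt d$.

Every $z$ in (a) has norm at most $1$. For $q/(2N)$, this follows from $\|q\|\le1.01\|G\|$, a consequence of Lemma 2.4(1). So these maps are bounded by $1$, and
$$\sum_i\pi_i\langle z,u_i\rangle^2=\eta z^\top G_+z\le\alpha .$$

The map (b) takes values in $[0,1]$. Its weighted sum of squares is therefore at most its weighted sum, which is $\eta\langle\widetilde G,G_+\rangle/N\le\alpha$.

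For (c), Lemma 2.4(1) gives $\|\Theta_i\|\le2.02$, so the map has norm at most $1$. By Lemma 2.4(2),
$$\sum_i\pi_i\|\widetilde G^{1/2}\Theta_i\|^2\le2(1.01)^2\eta\langle\widetilde G,G_+\rangle+4\eta\|\widetilde G\|\|G_+\|\le7\alpha N .$$

Lemma 2.6 now applies. Items 1 and 2 are its conclusions for (a), since $\gamma\sqrt{\overline W}=\sqrt d$. Items 3 and 4 follow from its conclusions for (b) and (c), together with $G\preceq\widetilde G$. ∎

When $\Phi<1/2$, we have $\hat\pi=0$ and $r=0$, so item 1 holds in that case too.

### 4.2 Change in the outer set

**Lemma 4.2.** The new state satisfies (3.1), the support of $x'\ge0$ contains $S$, and $W'\le W+3\sqrt d$.

*Proof.* The new slacks are $s_i'=s_i(1+\delta_i)>0$. For $i\in S$, we have $|\langle u_i,v+r\rangle|\le2\alpha+\gamma<1$, so $x_i'>0$. For other $i$, we have $x_i'=\hat\pi_i/s_i\ge0$. By (3.3),
$$H^{-1/2}\sum_ix_i'a_i=g-(v+r)+(\eta h+r)=(1+\beta)g .$$
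This proves (3.1). Finally,
$$\begin{aligned}
W'&=\sum_ix_i's_i+\Big\langle\sum_ix_i'a_i,\ y'-y\Big\rangle\\
&=W-\langle g,v+r\rangle+\sum_i\hat\pi_i+(1+\beta)\langle g,v\rangle\\
&=W+\sum_i\hat\pi_i-\langle g,r\rangle+\beta\langle g,v\rangle .
\end{aligned}$$
Each of the last three terms is at most $\sqrt d$, by Lemma 4.1 and (4.1). ∎

### 4.3 Potential change for the inner set

Substituting the update into the definition of $H$ gives
$$H^{-1/2}H'H^{-1/2}=\sum_i\kappa_i\big(w_i(1-\delta_i-\langle u_i,r\rangle)+\hat\pi_i\big)u_iu_i^\top=:I+\Delta .\tag{4.2}$$
Since $\kappa_i(1-\delta_i)=1-2\kappa_i\delta_i$,
$$\Delta=\sum_i\kappa_i\hat\pi_iu_iu_i^\top-2T[v]-T[r].\tag{4.3}$$
We first expand the potential. The expansion needs only a lower bound on the eigenvalues of $\Delta$.

**Lemma 4.3.** We have
$$\Phi'-\Phi\le-p\big(\langle G,\Delta\rangle+2\langle h,v\rangle\big)+20p^2\big(\langle G,\Delta^2\rangle+N\|v\|^2\big).$$

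*Proof.* Drop the nonnegative terms $\hat\pi_i$ from (4.2). Then (4.1) and Lemma 4.1(1) give $\Delta\succeq-5\alpha I$. Let $e_i=u_i/\|u_i\|$ and
$$z_i=e_i^\top\big((I+\Delta)^{-1}-I\big)e_i,\qquad\text{so that}\qquad\frac{\ell_i'}{\ell_i}=\frac{1+z_i}{(1+\delta_i)^2}.$$
We have $(I+\Delta)^{-1}-I=-\Delta(I+\Delta)^{-1}=-\Delta+\Delta^2(I+\Delta)^{-1}$. It follows that
$$z_i\le6\alpha,\qquad z_i\le-e_i^\top\Delta e_i+2e_i^\top\Delta^2e_i,\qquad z_i^2\le4e_i^\top\Delta^2e_i .$$

Put $\xi_i=z_i-2\delta_i+2\delta_i^2$. Then $\ln(\ell_i'/\ell_i)\le\xi_i$, $\ p\xi_i\le11p\alpha\le1$, and $\xi_i^2\le2z_i^2+18\delta_i^2$. Since $e^\theta\le1+\theta+\theta^2$ for all $\theta\le1$,
$$(\ell_i'/\ell_i)^p\le1-p\big(e_i^\top\Delta e_i+2\delta_i\big)+20p^2\big(e_i^\top\Delta^2e_i+\delta_i^2\big).$$
Multiply by $\ell_i^{\,p}$ and sum over $i$, using
$$\sum_i\ell_i^{\,p}e_ie_i^\top=G,\qquad\sum_i\ell_i^{\,p}\delta_i=\langle h,v\rangle,\qquad\sum_i\ell_i^{\,p}\delta_i^2=v^\top G_+v\le N\|v\|^2 .\qquad∎$$

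The next lemma shows that the cuts outweigh the interior-point step to first order.

**Lemma 4.4.** If $\Phi\ge1/2$, then $\langle G,\Delta\rangle+2\langle h,v\rangle\ge\alpha N/10$.

*Proof.* Separating the constraints with $\ell_i\ge0.99$ from the others gives
$$G_+\succeq0.99\,G-m\,(0.99)^pI\succeq0.99\,G-\frac{I}{1000d}.$$
Also, $\|G\|^2\ge(\operatorname{tr}G)^2/d\ge\operatorname{tr}G/(2d)$. Hence $\langle G,G_+\rangle\ge0.98\|G\|^2$. By Lemma 4.1(3),
$$\sum_i\kappa_i\hat\pi_i\,u_i^\top Gu_i\ge1.01^{-2}\sum_i\hat\pi_i\,u_i^\top\widetilde Gu_i\ge0.96\,\eta\|G\|^2-\gamma N .$$

Next substitute $v=\eta h-\beta g$. Lemma 2.4(1) and (4.1) give
$$-2\langle G,T[v]\rangle+2\langle h,v\rangle\ge-2.02\,\eta\|G\|\|h\|+2\eta\|h\|^2-3L^{-4}N .$$
Combining these bounds with (4.3) and Lemma 4.1(2),
$$\langle G,\Delta\rangle+2\langle h,v\rangle\ge\eta\big(0.96\|G\|^2-2.02\|G\|\|h\|+2\|h\|^2\big)-3(\gamma+L^{-4})N .$$

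For all real $a,b$, we have $0.96a^2-2.02ab+2b^2\ge0.18(a+b)^2$, because $2.38^2<4\cdot0.78\cdot1.82$. Since $N\le1.01(\|G\|+\|h\|)$, the first term on the right is at least $\eta N^2/6=\alpha N/6$. The error term is $O(\alpha N/L)$, which proves the lemma. ∎

**Lemma 4.5.** We have $\Phi'\le\max\{\Phi,\,0.6\}$.

*Proof.* Suppose first that $\Phi<1/2$. Then $\hat\pi=0$, $r=0$ and $|\delta_i|\le L^{-4}$. By (4.2), $\ell_i'\le e^{5L^{-4}}\ell_i$, so $\Phi'\le e^{5/L^2}/2\le0.6$.

Now suppose that $\Phi\ge1/2$. By (4.3), $\Delta=D+E$, where
$$D=\sum_i\kappa_i\pi_iu_iu_i^\top-2T[v],\qquad\|D\|\le1.01\,\eta\|G_+\|+2.02\|v\|\le6\alpha .$$
Lemma 4.1(4) then gives
$$\langle G,\Delta^2\rangle\le2\langle G,D^2\rangle+2\langle G,E^2\rangle\le72\alpha^2N+18\gamma^2N .$$
By Lemmas 4.3 and 4.4,
$$\Phi'-\Phi\le-p\alpha N/10+1600\,p^2\alpha^2N .$$
This is negative because $p\alpha=1/L$. ∎

### 4.4 Total pass and space complexity

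*Proof of Theorem 1.2.* The initial state has $\Phi\le1/2$, $W=8d$ and $t=1/U$, by Lemma 5.1. By induction with Lemmas 4.2 and 4.5, every later state satisfies (3.1), together with
$$\Phi\le0.6,\qquad W\le8d+3\tau\sqrt d=O(dL^{11}).$$
Since $L$ is large, $W\le\overline W/2$, and every state is valid.

At termination, $t\ge e^{5L}/U$. Since $dU\le\epsilon2^L$, inequality (3.2) gives
$$\langle c,y\rangle-\mathrm{OPT}(S)\le dL^{12}Ue^{-5L}\le\epsilon/2 .$$

The algorithm makes at most $2\tau=\widetilde O(\sqrt d)$ passes. Each iteration adds $\widetilde O(\sqrt d)$ constraints to $S$, so $|S|=\widetilde O(d)$. Within an iteration, it holds $\widetilde O(d)$ further rows and numbers. Section 5.2 shows that $\widetilde O(1)$ bits per number suffice, at the cost of at most $\epsilon/2$ in accuracy, and that all local computations fit in $\widetilde O(dk)$ bits. ∎

## 5 Initialization and precision

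### 5.1 Constructing an initial state

**Lemma 5.1.** Under (1.1), there is an explicit valid state with $\Phi\le1/2$, $W=8d$ and $t=1/U$.

*Proof.* Let $y=0$. Give the box constraint $\pm y_j\ge-1$ the multiplier $4\pm tc_j/2$, and give all other constraints multiplier zero. Then (3.1) holds, $W=8d$ and $H=8I$. By (1.1), $\ell_i=\|a_i\|^2/(8b_i^2)\le1/2$. Hence $\Phi\le m2^{-p}\le1/2$. ∎

**Removing assumption (1.1).** Add a variable $z\in[-1,1]$ and write $\nu=3kU(1+z)\ge0$. Replace each streamed constraint by
$$\langle a_i,y\rangle+\nu\ge b_i,\tag{5.1}$$
and add $\Lambda\nu$ to the objective, for a positive integer $\Lambda$. Each new row has norm at most $4kU$, and its slack at the origin is at least $2kU$. So the new program satisfies (1.1).

Suppose the original program is feasible, with value $\mathrm{OPT}$, and take $\Lambda=\lceil(2dU+1)/\epsilon\rceil$. Theorem 1.2 returns a point with $\langle c,y\rangle+\Lambda\nu\le\mathrm{OPT}+\epsilon$. This forces $\nu\le\epsilon$. Thus $y$ has value at most $\mathrm{OPT}+\epsilon$ and violates no constraint by more than $\epsilon$.

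### 5.2 Finite precision and working space

**Lemma 5.2.** In a valid state with $t\le e^{11L}$, all $s_i$, all $\ell_i$ and all eigenvalues of $H$ lie between $2^{-O(L)}$ and $2^{O(L)}$. Also, $x_i\le2^{O(L)}$ for all $i$.

*Proof.* By (1.1) and (3.1),
$$\sum_ix_i\|a_i\|\le-2\sum_ix_ib_i=2(W-t\langle c,y\rangle)\le Q$$
for some $Q=2^{O(L)}$. This bounds $x$. Since $\ell_i\le1$, we have $|\langle a_i,z\rangle|/s_i\le\sqrt{z^\top Hz}$ for every $z$. Therefore
$$z^\top Hz=\sum_i\frac{x_i}{s_i}\langle a_i,z\rangle^2\le Q\|z\|\sqrt{z^\top Hz},$$
so $H\preceq Q^2I$. Because $\mathcal K_{\rm in}$ lies in the box, $H\succeq I/d$. Finally, $s_i^2\ge a_i^\top H^{-1}a_i\ge Q^{-2}$ and $s_i\le2kU$. The bounds on $\ell_i$ follow. ∎

**Working space.** No dense matrix is stored. We keep $h,g,v,r,q$ multiplied by $H^{1/2}$, which makes each a linear combination of the vectors $a_i/s_i$. Every scalar that the algorithm needs is then computed from expressions such as
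$$\langle u_i,u_j\rangle=\frac{a_i^\top H^{-1}a_j}{s_is_j}.$$
This includes $\|\widetilde G\|$. It also includes the tests (2.1) for map (c), which involve only the numbers $\operatorname{tr}(\Theta_i\widetilde G\Theta_{i'})$.

By Fact 2.1, entries of $H^{-1}$ can be recomputed to $\widetilde O(1)$ bits from the stored state whenever they are needed. Each exhaustive search keeps one candidate at a time. The total working space is therefore $\widetilde O(dk)$ bits.

**Rounding.** Keep $B=L^4$ fractional bits in the state, the accumulators and the weights $\pi_i$. Round the multipliers $x_i$ and the sparsifier coefficients $\ell_i^{p-1}/s_i^2$ upward.

By Lemma 5.2, these coefficients and $N$ lie between $2^{-O(L^3)}$ and $2^{O(L^3)}$. Rounding thus changes each coefficient by a relative amount at most $2^{-B/2}$, and the sparsifier still satisfies $G\preceq\widetilde G\preceq1.01G$. It changes $h,q,v,r$ and $\pi$ by at most $2^{-B/2}$. Rounding the new state increases any $\ell_i$ by a factor of at most $1+2^{-B/2}$.

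The comparisons also tolerate error. Accepting (2.1) with additive tolerance $2^{-B}$ adds at most $JP2^{-B}$ to the thinning error. The proofs in Section 4 hold if the threshold $1/2$ is replaced by any value in $[0.49,0.51]$.

Consequently, each iteration adds at most $2^{-B/3}$ to the bounds on $\Phi'$ and $W'$, and moves the vector $t^{-1}\sum_ix_ia_i$ by at most $2^{-B/3}$ in $\ell_1$ norm. The iterations use $c$ only through this vector. Since $\tau=2^{O(L)}$, all states remain valid for a perturbed objective $c'$ with $\|c'-c\|_1\le\epsilon/4$. This changes the final bound from (3.2) by at most $\epsilon/2$, as required.

## References

- **[AJJ+22]** S. Assadi, A. Jambulapati, Y. Jin, A. Sidford, K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. SODA 2022.
- **[BBE+22]** J. Blikstad, J. van den Brand, Y. Efron, S. Mukhopadhyay, D. Nanongkai. Nearly optimal communication and query complexity of bipartite matching. FOCS 2022.
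- **[BCP83]** A. Borodin, S. Cook, N. Pippenger. Parallel computation for well-endowed rings and space-bounded probabilistic machines. Information and Control, 1983.
- **[BLSS20]** J. van den Brand, Y. T. Lee, A. Sidford, Z. Song. Solving tall dense linear programs in nearly linear time. STOC 2020.
- **[BSS12]** J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput., 2012.
- **[BSW26]** J. van den Brand, Z. Song, A. Weng. Computing flows in subquadratic space. arXiv:2605.09547.
- **[CLS19]** M. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. STOC 2019.
- **[CM96]** B. Chazelle, J. Matoušek. On linear-time deterministic algorithms for optimization problems in fixed dimension. J. Algorithms, 1996.
- **[Csa76]** L. Csanky. Fast parallel matrix inversion algorithms. SIAM J. Comput., 1976.
- **[DJL+22]** S. Dong, H. Jiang, Y. T. Lee, S. Padmanabhan, G. Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. arXiv:2208.03811.
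- **[FKM+05]** J. Feigenbaum, S. Kannan, A. McGregor, S. Suri, J. Zhang. On graph problems in a semi-streaming model. Theoret. Comput. Sci., 2005.
- **[GO16]** V. Guruswami, K. Onak. Superlinear lower bounds for multipass graph processing. Algorithmica, 2016.
- **[HK73]** J. Hopcroft, R. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. SIAM J. Comput., 1973.
- **[JLS19]** A. Jambulapati, Y. P. Liu, A. Sidford. Parallel reachability in almost linear work and square root depth. FOCS 2019.
- **[LS14]** Y. T. Lee, A. Sidford. Path finding methods for linear programming. FOCS 2014.
- **[LSZ+23]** S. C. Liu, Z. Song, H. Zhang, L. Zhang, T. Zhou. Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching. ICALP 2023.
- **[Pin94]** I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. Ann. Probab., 1994.

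## Appendix A: Applications to graphs

In both applications, we run Theorem 1.2 with $\epsilon=1/2$. The stored set then satisfies
$$\mathrm{OPT}(S)\le\mathrm{OPT}([m])\le\mathrm{OPT}(S)+1/2 .\tag{A.1}$$

### A.1 Maximum-weight bipartite matching

*Proof of Theorem 1.3.* Let $c_{uv}$ be the weight of edge $uv$. For $y\in[-1,1]^n$, write $f_v=C(1+y_v)\in[0,2C]$, and consider
$$\min\sum_vf_v\quad\text{subject to}\quad f_u+f_v\ge c_{uv}\ \text{ for every edge }uv .$$
In the variables $y$, each edge row has norm $\sqrt2\,C$ and slack $2C-c_{uv}\ge C$ at the origin. So (1.1) holds, with $d=n$, $k=2$ and $U=2C$.

Egerváry's theorem states that, in a bipartite graph, the minimum of $\sum_vf_v$ over nonnegative $f$ satisfying these constraints equals the maximum weight of a matching. The bound $f_v\le2C$ does not affect the minimum.

This applies both to the input graph and to the stored subgraph. Their maximum matching weights are integers, so (A.1) shows that they are equal. The stored subgraph has $\widetilde O(n)$ edges, and we compute a maximum-weight matching of it in memory. ∎

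### A.2 Shortest paths

*Proof of Theorem 1.4.* Let $o$ be the source and $c_{uv}$ the length of arc $uv$. Set $f_o=0$, and $f_v=3nC\,y_v$ for $v\ne o$. Apply construction (5.1) with $\Lambda=n^2$ to obtain
$$\min\ n^2\nu-\sum_vf_v\quad\text{subject to}\quad f_v\le f_u+c_{uv}+\nu\ \text{ for every arc }uv .$$

For a set $A$ of input arcs, add an artificial arc of length $3nC$ from $o$ to every other vertex. This creates no negative cycle. Let $D_A(v)$ be the distance from $o$ to $v$ in the resulting graph.

Sum the constraints along a shortest path, using the box constraint for an artificial arc. This gives $f_v\le D_A(v)+n\nu$ at every point feasible for $A$. Conversely, $f=D_A$ with $\nu=0$ is feasible. The optimum under the arcs $A$ is therefore the integer $-\sum_vD_A(v)$.

By (A.1), this sum is the same for the stored arcs and for all input arcs. Deleting arcs cannot decrease a distance, so the two distances agree at every vertex.

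A simple path of input arcs has length less than $nC$, while a simple path using an artificial arc has length at least $2nC$. Hence the stored subgraph has the same vertices reachable from $o$ as the input, at the same distances. We compute a shortest-path tree of this subgraph in memory. ∎
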